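\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbf G}
\newcommand{\T}{\mathbf T}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Gal}{Gal}
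\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Heegner points and ranks in Kummer towers]{Twisted Heegner points and Mordell--Weil ranks\\of elliptic curves in Kummer towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a totally real field, let $a$ be an element of this field that is divisible by a prime of multiplicative reduction and let $p$ be an ordinary prime for $E$. Under explicit conditions on $E[p]$ and on the bad primes, we prove that there is a number field $k$ such that, for all $n$, the rank of $E$ is at least $n$ over $k(a^{1/p^n})$ and at least $p^n-1$ over $k(\mu_{p^n},a^{1/p^n})$. Nothing is assumed about the rank, the Selmer groups or the Iwasawa invariants of $E$. In particular, every elliptic curve over a totally real field with non-integral $j$-invariant has infinite rank in some radical tower. The points come from a different Shimura curve at each layer. We show that they have infinite order by combining an equivariant Taylor--Wiles construction with Smith theory and the equidistribution of CM points.
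\end{abstract}

\maketitle

\section{Introduction}

Let $F_0$ be a totally real field and let $E$ be a semistable modular elliptic curve over $F_0$. Write $a_v$ for the trace of Frobenius of $E$ at a prime $v$ of good reduction. Given an odd prime $p$ and a finitely generated subgroup $A\subset F_0^\times$, set
\[ K_n:=F_0(\mu_{p^n}),\qquad F_n:=K_n^+,\qquad L_n:=K_n\bigl(A^{1/p^n}\bigr)\qquad(n\geq1). \]
The union of the $L_n$ is a $p$-adic Lie extension of $F_0$, known as a \emph{false Tate curve extension} when $A$ has rank one. For $F_0=\Q$ and $A=\langle a\rangle$, the picture is as follows.
\begin{itemize}
\item V. Dokchitser (\cite{Dok}) computed the root numbers of the Artin twists of $E$ in this tower. Under suitable local conditions, they predict that $E$ has rank at least $n$ over $\Q(a^{1/p^n})$ and at least $p^n-1$ over $L_n$.
\item Under Iwasawa-theoretic hypotheses, Coates--Fukaya--Kato--Sujatha (\cite{CFKS}) proved such lower bounds for Selmer coranks, and Hachimori--Venjakob (\cite{HV}) proved upper bounds of order $p^n$.
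\item Darmon--Tian (\cite{DT}) observed that $L_n$ lies in a ring class field of $K_n$, and proposed that the predicted points are Heegner points coming from Shimura curves over the fields $F_n$.
\end{itemize}
The difficulty is to prove that these Heegner points have infinite order. The theorems of Cornut and Vatsal concern a fixed Shimura curve, whereas here both the curve and its field of definition change with $n$. We know of no published proof that an elliptic curve has unbounded rank in a tower $k(a^{1/p^n})$. In this paper we obtain the predicted growth, after one finite extension of the ground field, for curves of arbitrary rank.

Let $\bar\rho:G_{F_0}\rightarrow\GL_2(\F_p)$ be the representation on $E[p]$. We work under the following conditions on $p$.

\begin{assumption} \label{ass}
\begin{enumerate}
\item $p\geq7$ splits completely in $F_0$, and at each $\p\mid p$ the curve $E$ has good reduction and $a_\p\not\equiv0,\pm1\pmod p$;
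\item $\bar\rho$ is surjective;
\item $p\nmid\ord_v(j_E)$ for every prime $v$ of bad reduction.
\end{enumerate}
\end{assumption}

If $E$ has no complex multiplication then, by results of Serre (\cite{Se1}, \cite{Se2}), these conditions hold for all totally split primes outside a set of density zero. The second assumption governs the signs of the functional equations.

\begin{assumption} \label{ass2}
\begin{enumerate}
\item There is a prime $\q_0$ of bad reduction such that $\N\q_0$ has even order modulo $p$ and $\ord_{\q_0}(A)\not\subset p\Z$;
\item if $[F_1:\Q]$ is even then there is also a prime $\q_0'$ of bad reduction such that $\N\q_0'$ has even order modulo $p$ and $\ord_{\q_0'}(A)=0$.
\end{enumerate}
\end{assumption}

Choose $m\geq1$ so that the primes of $K_m$ above $\q_0$ are inert in all the $K_n$ with $n\geq m$, and let $\q$ be one of them. The following is the main theorem of the paper; it is proved as Theorem \ref{main-body}.

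\begin{theorem} \label{main}
There is a ring class character $\chi$ of $K_m$, of order prime to $p$, with the following properties for every $n\geq m$ and every character $\psi$ of $\Gal(L_n/K_n)$.
\begin{enumerate}
\item If $\psi$ is unramified at $\q$ then $L(E/K_n,\chi\psi,1)\neq0$.
\item If $\psi$ is ramified at $\q$ then $L(E/K_n,\chi\psi,s)$ has a simple zero at $s=1$, and the $\chi\psi$-eigenspace of $G_{K_n}$ in $E(\bar\Q)\otimes\C$ is a line spanned by a Heegner point.
\end{enumerate}
\end{theorem}

The proof has three parts. Let $g_n$ be the primitive ordinary eigenform attached to $E$ on a definite quaternion algebra over $F_n$ ramified at $\q$. The $p$-group $\Gal(F_n/F_m)$ acts on the finite set on which $g_n$ is defined. We first show that, modulo $p$, the restriction of $g_n$ to the fixed points is a \emph{non-zero} multiple of $g_m$. For this we patch in the nearly ordinary setting, where the group acts on the patched ring by permuting the variables, so that the patched module has an invariant generator. It follows that a toric period that is a $p$-adic unit over $K_m$ remains a unit over every $K_n$. Next, the equidistribution theorem of Cornut--Vatsal (\cite{CV}), applied over $F_m$ only, provides a character $\chi$ whose period is a unit. It is this step that makes hypotheses on Selmer groups unnecessary. Finally, we express the $\q$-adic valuation of the Tate parameter of a Heegner point over $K_n$ in terms of the same period. Its denominator shows that the point is not defined over a smaller field.

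Let $k$ be the cyclic extension of $K_m$ cut out by $\chi$. Counting characters gives the following lower bounds (Theorem \ref{rank-body}).

\begin{theorem} \label{rank-intro}
For $n\geq m$ one has $\rank E(kL_n)\geq(1-p^{-n})[L_n:K_n]$. If $a\in A$ and $p\nmid\ord_{\q_0}(a)$ then $\rank E\bigl(k(a^{1/p^n})\bigr)\geq n$ for all $n$.
\end{theorem}

For instance, every semistable curve over $\Q$ with a bad prime $q$ has infinite rank over $k(q^{1/p^\infty})$, with $k/\Q$ solvable, for a set of primes $p$ of density $1/4$ (Corollary \ref{Q-coro}). By potential modularity, the theorem also applies to any elliptic curve over a totally real field with non-integral $j$-invariant (Corollary \ref{general-coro}). We stress that we do not prove the prediction of \cite{Dok} over $F_0$ itself, and that we give no bound on the degree of $k$. Supersingular primes and curves with integral $j$-invariant are not covered.

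Several ideas used below are due to others. Smith theory was applied to base change by Clozel (\cite{Cl}), in the cyclotomic tower, and by Treumann--Venkatesh (\cite{TV}). Congruences between the layers of a tower were proved for CM curves and Hecke characters by Bouganis (\cite{Bo}) and D. Kim (\cite{Kim}). Freeness of Hecke modules by patching is due to Diamond (\cite{Di}) and Fujiwara (\cite{Fu}). The construction of $\chi$ follows Vatsal (\cite{Va}), and the link between Heegner points, component groups and toric periods goes back to Bertolini--Darmon and Edixhoven (\cite{BD}).

\section{Quaternionic forms in the cyclotomic tower} \label{sec2}

Assumptions \ref{ass} and \ref{ass2} are in force until \S\ref{examples}. Here we introduce the eigenforms whose periods will be studied.

\subsection{The quaternion algebra}

We have $\Gal(K_n/F_0)=(\Z/p^n\Z)^\times$. The primes above $p$ are totally ramified in $K_n/F_0$, with residue field $\F_p$, and the other finite primes are unramified. If the norm of a prime of $F_0$ has even order modulo $p$ then its decomposition group contains $-1$, so the primes of $F_n$ above it are inert in $K_n$.

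Put $F:=F_m$ and $K:=K_m$. From now on $n\geq m$, and we set
\[ G:=\Gal(F_n/F),\qquad e:=|G|=p^{n-m}. \]
The letter $\q$ also denotes the primes of $F$, $F_n$ and $K_n$ determined by $\q$.

Let $\Sigma:=\{\q\}$ if $[F:\Q]$ is odd. Otherwise let $\Sigma:=\{\q,\q'\}$, where $\q'$ is a prime of $F$ above $\q_0'$. Let $B$ be the totally definite quaternion algebra over $F$ whose ramified finite primes are those in $\Sigma$. As $e$ is odd, $B\otimes_FF_n$ is ramified at the finite primes above $\Sigma$ and at no others. Fix an embedding $K\subset B$ and consider the algebraic groups
\[ \T:=K^\times/F^\times\ \subset\ \G:=B^\times/F^\times \]
over $F$. We write $\hat F_n$ for the finite adeles of $F_n$; a superscript indicates omitted places. A \emph{ring class character} of $K_n$ is a character of finite order of $\T(F_n)\backslash\T(\hat F_n)$, viewed also as a character of $G_{K_n}$. Restriction from $G_K$ to $G_{K_n}$ corresponds to composition with the norm $\T(\hat F_n)\rightarrow\T(\hat F)$. Fix an isomorphism $\C\simeq\bar\Q_p$. Congruences are modulo the maximal ideal of $\bar\Z_p$.

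The sets $H^1(G,\G(F_n))$ and $H^1(G,\T(F_n))$ are trivial. Indeed, the first classifies the quaternion algebras over $F$ that become isomorphic to $B$ over the odd degree extension $F_n$, and the second is a $p$-group contained in $H^1(F,\T)=F^\times/\N K^\times$.

\begin{lemma} \label{eisenstein}
\begin{enumerate}
\item If $H/F_n$ is finite abelian then infinitely many primes $w$ of $F_n$ split completely in $H$ and satisfy $a_w\not\equiv\N w+1$.
\item Let $\phi:\G(F_n)\backslash\G(\hat F_n)\rightarrow\F_p$ be a non-zero function, right invariant under an open subgroup, with $T_w\phi=a_w\phi$ for almost all $w$. If $v$ is a prime of $F_n$ not above $\Sigma$ then $\phi$ is not right invariant under $\SL_2(F_{n,v})$.
\end{enumerate}
\end{lemma}

\begin{proof} The group $\SL_2(\F_p)$ is perfect, so it lies in $\bar\rho(G_H)$ for every solvable extension $H/F_0$. For (1), take $w$ split in $H$ with $\bar\rho(\Frob_w)=-1$. If $\phi$ in (2) were invariant then, by strong approximation, it would factor through the reduced norm. We would then have $T_w\phi=(\N w+1)\phi$ for almost all $w$ that split in a certain abelian extension, contrary to (1). \end{proof}

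\subsection{Shimura sets and eigenforms} \label{forms}

For each finite prime $w$ of $F_n$ define a transitive $\G(F_{n,w})$-set $\X_w$ as follows. If $E$ has good reduction at $w$, it is the set of vertices of the Bruhat--Tits tree. If $E$ has bad reduction at $w$ and $w$ is not above $\Sigma$, it is the set of oriented edges. If $w$ is above $\Sigma$, it is $\Z/2\Z$, with the action given by the valuation of the reduced norm. Let $\X_n$ be the restricted product of the $\X_w$, and let $\X_n^p$ be the restricted product over $w\nmid p$. For $s\geq1$ define $\X_n(s)$ by replacing vertices with non-backtracking paths of length $s$ at every $\p\mid p$. The group $\G(\hat F_n)\rtimes G$ acts on these sets, and the quotients
\[ Y_n:=\G(F_n)\backslash\X_n,\qquad Y_n(s):=\G(F_n)\backslash\X_n(s) \]
are finite.

In an unramified extension of local fields, the fixed subtree of the Galois group is the tree of the base field. Indeed, it is connected, and the fixed neighbours of a vertex of the smaller tree are the rational points of a projective line over the residue field. Hence
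\begin{equation} \label{fixed-away}
(\X_n^p)^G=\X_m^p.
\end{equation}

By cyclic base change and the Jacquet--Langlands correspondence, the functions $Y_n\rightarrow\Z$ on which almost every $T_w$ acts as $a_w$ form a free $\Z$-module of rank one. Let $f_n$ be a generator. For $\p\mid p$ let $\alpha_\p\in\Z_p^\times$ be the unit root of $X^2-a_\p X+p$. Given a function $\phi$ of a vertex at $\p$, its \emph{stabilization} is the function
\[ (y\rightarrow y')\longmapsto\alpha_\p\phi(y')-\phi(y) \]
of an oriented edge. Stabilizing $f_n$ at all $\p\mid p$ gives $g_n:Y_n(1)\rightarrow\Z_p$. If $U_\p$ denotes summation over the $p$ successors of an oriented edge then $U_\p g_n=\alpha_\p g_n$. We also regard $g_n$ as a function on $Y_n(s)$, by means of the last edges of the paths.

\begin{lemma} \label{primitive}
The function $g_n$ is $G$-invariant and non-zero modulo $p$.
\end{lemma}

\begin{proof} The group $G$ has odd order and preserves $\Z f_n$, so it fixes $f_n$ and $g_n$. If the stabilization of $\phi$ at $\p$ vanishes modulo $p$ then $\phi$ takes congruent values at vertices at distance two, so its reduction is invariant under $\SL_2(F_{n,\p})$. Now apply part (2) of Lemma \ref{eisenstein} at each $\p$ in turn. \end{proof}

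An element of order $p$ in $\PGL_2(F_{n,\p})$ fixes no end of the tree, because $\mu_p\not\subset F_{n,\p}$. Its fixed set is therefore bounded, and such elements fall into finitely many conjugacy classes. Consequently, for $s$ large,
\begin{equation} \label{neat}
\text{the stabilizers in $\G(F_n)$ of the points of $\X_n(s)$ are finite of order prime to $p$.}
\end{equation}

\section{Equivariant patching and restriction to fixed points} \label{sec3}

In this section we compare $g_n$ with $g_m$ modulo $p$. Fix an $s$ satisfying \eqref{neat}. Let $\cO$ be the ring of Witt vectors of a finite field $\F\supset\F_{p^2}$.

\subsection{Adjoint Selmer groups}

Let $W:=\mathrm{ad}^0\bar\rho\otimes\F$. At $\p\mid p$, the ordinary line in $E[p]$ defines a filtration $\mathfrak u\subset\mathfrak b\subset W$ with graded pieces $\omega\eta^{-2}$, $1$, $\omega^{-1}\eta^2$. Here $\omega$ is the cyclotomic character and $\eta$ is unramified with $\eta(\Frob_\p)=a_\p$. Over $F_{n,\p}$ the character $\omega$ is ramified and $\eta^2\neq1$, so that
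\begin{equation} \label{H0}
H^0(F_{n,\p},W/\mathfrak b)=0,\qquad H^0\bigl(F_{n,\p},(W/\mathfrak u)(1)\bigr)=0.
\end{equation}

A \emph{Taylor--Wiles set of level $j\geq n$} is a finite set $Q$ of good primes $v$ of $F$ such that $\N v\equiv1\pmod{p^j}$ and $\bar\rho(\Frob_v)$ has distinct eigenvalues. These primes split completely in $F_n$. Let $\Sel_Q(F_n)\subset H^1(F_n,W)$ consist of the classes that are unramified outside $p$ and $Q$ and vanish in $H^1(F_{n,\p},W/\mathfrak b)$ for all $\p\mid p$. The dual Selmer group $\Sel_Q^*(F_n)\subset H^1(F_n,W(1))$ consists of the classes that are unramified outside $p$, trivial above $Q$, and zero in each $H^1(F_{n,\p},(W/\mathfrak u)(1))$.

There is an integer $r$ such that, for every $j$, some Taylor--Wiles set $Q_j$ of level $j$ and cardinality $r$ satisfies $\Sel^*_{Q_j}(F)=0$. This is the usual Chebotarev argument (\cite[Theorem 2.49]{DDT}, \cite[Proposition 3.2.5]{Ki}), which applies since $p\geq7$ and $\bar\rho(G_K)=\SL_2(\F_p)$. Put $b:=r+[F:\Q]$.

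\begin{lemma} \label{free-tangent}
The $\F[G]$-module $\Sel_{Q_j}(F_n)$ is free of rank $b$.
\end{lemma}

\begin{proof} Neither $W$ nor $W(1)$ has invariants over $F_n$, so restriction identifies their $H^1$ over $F$ with the $G$-invariants of their $H^1$ over $F_n$. A class over $F$ satisfies one of our local conditions if and only if its restriction does. Away from $p$ this holds because $F_n/F$ is unramified there and split at $Q_j$. At $p$ it follows from \eqref{H0} and inflation-restriction. Thus
\[ \Sel_{Q_j}(F_n)^G=\Sel_{Q_j}(F),\qquad\Sel^*_{Q_j}(F_n)^G=0, \]
and $\Sel^*_{Q_j}(F_n)=0$ because $G$ is a $p$-group.

We compute $\dim\Sel_{Q_j}(F_n)$ by the Greenberg--Wiles formula. Each place contributes the dimension of the local condition minus that of the local $H^0(W)$. By \eqref{H0}, the condition at $\p$ is isomorphic to $H^1(F_{n,\p},\mathfrak b)$, and $H^0(\mathfrak b)=H^0(W)$, $H^2(\mathfrak b)=0$. Hence $\p$ contributes $2[F_{n,\p}:\Q_p]$. A real place contributes $-1$, a prime above $Q_j$ contributes $1$, and the other places contribute $0$. The total is $[F_n:\Q]+er=eb$. In the same way $\dim\Sel_{Q_j}(F)=b$.

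An $\F[G]$-module whose invariants have dimension $b$ embeds in the injective module $\F[G]^b$. The lemma follows by comparing dimensions. \end{proof}

\subsection{An invariant generator}

Localize the module of functions $Y_n(s)\rightarrow\cO$ at the maximal ideal $\m$ of the Hecke algebra generated by $p$, the $T_w-a_w$ and the $U_\p-\alpha_\p$. Let $M$ be the $\cO$-dual of this localization. It is a $G$-stable direct summand of $\cO[Y_n(s)]$. Let $\mathbb T\subset\mathrm{End}(M)$ be the $\cO$-algebra generated by the $T_w$ at the good primes $w\nmid p$.

\begin{proposition} \label{generator}
There is a $G$-invariant element of $M$ that generates $M$ over $\mathbb T$.
\end{proposition}

\begin{proof} \emph{Step 1: finite levels.} For each $j\geq n$ choose $s_j\geq s$, with $s_j\rightarrow\infty$. For each $v\in Q_j$ choose an eigenvalue of $\bar\rho(\Frob_v)$, and use it at all the primes $w$ of $F_n$ above $v$. Let $\Delta_j$ be the maximal $p$-quotient of
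\[ \prod_{w\mid Q_j}(\cO_{F_n}/w)^\times\times\prod_{\p\mid p}(\cO_{F_n}/\p^{s_j})^\times. \]
Impose level $\Gamma_0(w)$ at the $w\mid Q_j$ and level $\Gamma_0(\p^{s_j})$ at the $\p\mid p$. Then pass to the kernel of the map to $\Delta_j$ given by the ratio of the diagonal entries. Define $M_j$ at this level as we defined $M$, localizing also at the chosen eigenvalues of the $U_w$. The level and the maximal ideal are $G$-stable, because a change of uniformizer multiplies $U_\p$ by an element of the $p$-group $\Delta_j$.

Let $R_j$ be the universal ring for the deformations of $\bar\rho|_{G_{F_n}}$ with cyclotomic determinant that satisfy the following conditions. At $\p\mid p$ they preserve a direct summand lifting the ordinary line; at the bad primes inertia acts unipotently; above $Q_j$ they are arbitrary; elsewhere they are unramified. By part (3) of Assumption \ref{ass}, $\bar\rho$ is ramified at the bad primes. The condition there is thus the minimal one, whose tangent space consists of the unramified classes. So the tangent space of $R_j$ is $\Sel_{Q_j}(F_n)$.

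We use three standard facts.
\begin{itemize}
\item[(a)] $M_j$ is free over $\cO[\Delta_j]$. Indeed, by \eqref{neat}, $\Delta_j$ acts freely on the Shimura set.
\item[(b)] Push-forward induces an isomorphism $(M_j)_{\Delta_j}\simeq M$. At $Q_j$, see \cite[\S2]{Ta}. At $\p$, it holds because $U_\p^{s_j-s}$ maps functions of level $\Gamma_0(\p^{s_j})$ to functions of level $\Gamma_0(\p^s)$.
\item[(c)] $R_j$ acts on $M_j$ so that the trace of $\Frob_w$ acts as $T_w$, and the operators in $\Delta_j$ belong to the image of $R_j$. This is local-global compatibility for nearly ordinary Hilbert modular forms (\cite{Wi}, \cite{Hi}, \cite[\S\S1--2]{Ta}).
\end{itemize}
Since $\bar\rho$ extends to $G_F$, the group $G$ acts on $R_j$ by conjugation, and this induces the natural action on $\Sel_{Q_j}(F_n)$. As $R_j$ is topologically generated by traces of Frobenius elements, the action of $G$ on $M_j$ is semilinear over $R_j$. Set
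\[ R_\infty:=\cO[\![X_{i,\sigma}:1\leq i\leq b,\ \sigma\in G]\!],\qquad\tau(X_{i,\sigma}):=X_{i,\tau\sigma}\quad(\tau\in G). \]
By Lemma \ref{free-tangent}, the cotangent space of $R_j/pR_j$ is free of rank $b$ over $\F[G]$. Lift a basis to elements $x_1,\dots,x_b$ of the maximal ideal of $R_j$. Then $X_{i,\sigma}\mapsto\sigma(x_i)$ defines a $G$-equivariant surjection $R_\infty\twoheadrightarrow R_j$.

\emph{Step 2: passage to the limit.} Let $S_\infty:=\cO[\![\Z_p^{eb}]\!]$, with maximal ideal $\mathfrak n$ and augmentation ideal $\mathfrak a$. The principal units of $F_n\otimes\Q_p$ form a free $\Z_p$-module of rank $[F_n:\Q]$. So there are surjections $\Z_p^{eb}\twoheadrightarrow\Delta_j$ such that, for each $i$, the kernel of $S_\infty\rightarrow\cO[\Delta_j]$ lies in $\mathfrak n^i$ for large $j$. By (c), the action of $S_\infty$ on $M_j$ lifts to a local homomorphism $\iota_j:S_\infty\rightarrow R_\infty$.

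Choose an $\cO$-basis of $M$, of cardinality $c$, and lift it to each $M_j$. For fixed $i$ and large $j$, this identifies $M_j/\mathfrak n^iM_j$ with the finite module $(S_\infty/\mathfrak n^i)^c$. The submodule $\mathfrak n^iM_j$ is stable under $R_\infty$, and also under $G$, which normalizes $\Delta_j$. By a diagonal argument we may pass to a subsequence along which, for each $i$, the actions of $R_\infty$ and $G$ on $(S_\infty/\mathfrak n^i)^c$ are eventually constant. We may also assume that the $\iota_j$ and the surjections $R_\infty\rightarrow R_j\rightarrow\mathbb T$ converge.

In the limit we obtain an $R_\infty$-module $M_\infty$ with a semilinear action of $G$. It is finite free over $S_\infty$, which acts through $R_\infty$. There is a $G$-equivariant isomorphism $M_\infty/\mathfrak aM_\infty\simeq M$, compatible with a surjection $R_\infty\twoheadrightarrow\mathbb T$. The depth of $M_\infty$ over $R_\infty$ is at least $1+eb=\dim R_\infty$, so $M_\infty$ is free over $R_\infty$ by the Auslander--Buchsbaum formula. Its rank equals that of $\Hom_{R_\infty}(M,\cO)$, where $R_\infty$ acts on $\cO$ through the eigenvalues of $E$. This is the module of ordinary eigenforms on $Y_n(s)$ attached to $E$, which is $\cO g_n$. Hence $M_\infty$ has rank one.

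\emph{Step 3: the generator.} Write $M_\infty=R_\infty\mu$ and $\sigma\mu=u_\sigma\mu$, so that $(u_\sigma)$ is a cocycle with values in $R_\infty^\times$. Let $I$ be the ideal generated by the $X_{i,\sigma}$. Modulo $I$, the cocycle is a homomorphism $G\rightarrow\cO^\times$, which is trivial as $\cO^\times$ has no $p$-torsion. Each $I^i/I^{i+1}$ has a basis of monomials permuted by $G$, so $H^1(G,I^i/I^{i+1})=0$ by Shapiro's lemma. Successive approximation gives $H^1(G,1+I)=0$. We may therefore choose $\mu$ invariant, and its image in $M$ has the required properties. \end{proof}

\begin{corollary} \label{fixed-point}
\begin{enumerate}
\item There is a $G$-fixed point of $\X_n(1)$ at which $g_n$ is a unit.
\item A function $Y_m(1)\rightarrow\F_p$ on which all the $T_v$ and $U_\p$ act as $a_v$ and $\alpha_\p$ is a multiple of the reduction of $g_m$.
\end{enumerate}
\end{corollary}

\begin{proof} Let $\mu=\sum_y\mu_y[y]\in\cO[Y_n(s)]$ be an invariant generator of $M$. By Lemma \ref{primitive}, the eigenform $g_n$ defines a surjection $M\rightarrow\cO$, so $\sum_y\mu_yg_n(y)$ is a unit. The non-trivial orbits of $G$ contribute multiples of $p$. Hence $g_n(y)$ is a unit for some $y\in Y_n(s)^G$.

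Lift $y$ to $\tilde y\in\X_n(s)$. The stabilizer of $\tilde y$ in $\G(F_n)\rtimes G$ maps onto $G$, and by \eqref{neat} the kernel has order prime to $p$. A Sylow $p$-subgroup of this stabilizer is thus a complement to $\G(F_n)$. It is conjugate to $G$ because $H^1(G,\G(F_n))$ is trivial. So $\tilde y$ can be chosen fixed by $G$, and its last edges give (1).

For (2), apply the proposition with $n=m$. It shows that $M/\m M$ has dimension one, and a function as in (2) is a linear form on this space. \end{proof}

\subsection{The base change congruence}

Let $\p\mid p$ and write $\mathcal T_n$ for the tree of $\PGL_2(F_{n,\p})$. The ends of $\mathcal T_n$ fixed by $G$ are the points of $\mathbb P^1(F_\p)$; we call them \emph{rational}. The union $\mathcal T$ of the lines joining rational ends is fixed by $G$. It is obtained from $\mathcal T_m$ by dividing each edge into $e$ parts. For an oriented edge $\varepsilon$ of $\mathcal T_m$, let $\varepsilon^\sharp$ be the middle part, with the same orientation. Together with \eqref{fixed-away}, this defines a $\G(\hat F)$-equivariant map
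\[ \X_m(1)\longrightarrow\X_n(1)^G,\qquad y\longmapsto y^\sharp. \]

\begin{theorem} \label{base-change}
There is $c_n\in\F_p^\times$ such that $g_n(y^\sharp)\equiv c_n\,g_m(y)$ for all $y\in\X_m(1)$.
\end{theorem}

\begin{proof} Fix $\p\mid p$ and consider $g_n$ as a function of the edge $\varepsilon$ at $\p$, all the other coordinates being given and $G$-fixed. Suppose that $\varepsilon$ is $G$-fixed. For every $i$, the value $\alpha_\p^ig_n(\varepsilon)$ is the sum of $g_n$ over the $i$-th successors of $\varepsilon$, and modulo $p$ only the fixed ones contribute. If no rational end lies beyond $\varepsilon$ then none of these is fixed for large $i$, and so $g_n(\varepsilon)\equiv0$. It follows that, for any fixed $\varepsilon$,
\begin{equation} \label{successors}
\alpha_\p g_n(\varepsilon)\equiv\sum_{\varepsilon'}g_n(\varepsilon'),
\end{equation}
where $\varepsilon'$ runs over the successors of $\varepsilon$ that have a rational end beyond them. These successors are fixed. If $\varepsilon$ lies in $\mathcal T$, they are its successors in $\mathcal T$.

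Define $h:Y_m(1)\rightarrow\F_p$ by $h(y):=g_n(y^\sharp)\bmod p$. We claim that $h\neq0$. Start from the point given by part (1) of Corollary \ref{fixed-point}. By \eqref{successors}, we can move its edge at $\p$ forward indefinitely, keeping $g_n$ a unit and keeping a rational end ahead. An edge outside $\mathcal T$ with a rational end ahead points towards $\mathcal T$. So the edge eventually enters $\mathcal T$, stays there, and reaches an edge of the form $\varepsilon^\sharp$. Doing this at each $\p$ proves the claim.

Applying \eqref{successors} $e$ times gives $U_\p h=\alpha_\p^eh=\alpha_\p h$. Now let $v\nmid p$ be a good prime of $F$. The value of $\bigl(\prod_{w\mid v}T_w\bigr)g_n$ at $y^\sharp$ is a sum over a $G$-set whose fixed points correspond to the neighbours of $y_v$. Hence $T_vh=\bigl(\prod_{w\mid v}a_w\bigr)h$. The residue degree $f$ of $w$ over $v$ is a power of $p$, so $a_w\equiv a_v^f$ and $\prod_{w\mid v}a_w\equiv a_v^e\equiv a_v$. We conclude by part (2) of Corollary \ref{fixed-point}. \end{proof}

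\section{Toric periods} \label{sec4}

We now find a character $\chi$ whose toric periods are units at all the layers at once.

\subsection{Gross points and their periods} \label{periods}

Let $S$ be a finite set of primes of $F$ containing those above $p$, the bad primes of $E$, and the primes at which some element of $A$ is not a unit. Let $S'$ be obtained from $S$ by removing $\Sigma$ and the primes above $p$. For $v\nmid p$, write $V_v^0$ for the image of $\cO_{K,v}^\times$ in $\T(F_v)$.

\begin{definition}
A point $x=(x_v)\in\X_m^p$ is \emph{adapted} if $x_v=0$ for $v\in\Sigma$ and there is a prime $\fr\notin S$ such that $x_v$ is moved by $V_v^0$ exactly when $v\in S'\cup\{\fr\}$.
\end{definition}

Let $x$ be adapted, and view it in $\X_n^p$. For $w\nmid p$, the stabilizer of $x_w$ in $\T(F_{n,w})$ is the image of the unit group of an order of $K_{n,w}$. This order is non-maximal exactly when $w$ is above $S'\cup\{\fr\}$. In that case the stabilizer is a pro-$\ell$ group, where $\ell$ is the residue characteristic of $w$.

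At $\p\mid p$ the extension $K_n/F_n$ is ramified, and the element of order two in $\T(F_{n,\p})$ inverts a unique edge of $\mathcal T_n$. Orient the corresponding edge $\varepsilon_\p$ of $\mathcal T_m$. The inverted edge of $\mathcal T_n$ is then $\varepsilon_\p^\sharp$. Let $y_{\p,0},y_{\p,1},\dots$ be the vertices of a ray that continues $\varepsilon_\p^\sharp$, starting from its head. The stabilizer of $y_{\p,s}$ in $\T(F_{n,\p})$ is the image of the unit group of the order of conductor $\p^s$. For $s=0$ it is a pro-$p$ group of index two, which acts transitively on the $p^i$ successors of $\varepsilon_\p^\sharp$ of any given depth $i$. Put $\varepsilon:=(\varepsilon_\p)_\p$ and $y_s:=(y_{\p,s})_\p$.

Let $V_n(s)$ be the stabilizer of $(y_s,x)$ in $\T(\hat F_n)$. Then
\begin{equation} \label{no-units}
\T(F_n)\cap V_n(s)=1,
\end{equation}
because this finite group embeds in a pro-$p$ group at $p$ and in a pro-$\ell$ group above $\fr$. Set $C_n(s):=\T(F_n)\backslash\T(\hat F_n)/V_n(s)$. For a character $\xi$ of $C_n(0)$, respectively of $C_n(s)$, define
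\[ \theta_n(\xi):=\sum_{t\in C_n(0)}\xi(t)\,g_n\bigl(t(\varepsilon^\sharp,x)\bigr),\qquad\Theta_n(\xi,s):=\sum_{t\in C_n(s)}\xi(t)\,f_n\bigl(t(y_s,x)\bigr). \]
A character $\chi$ of $C_m(0)$ gives, by composition with the norm, a character of $C_n(0)$ that we still call $\chi$.

\begin{proposition} \label{propagation}
If $\theta_m(\chi)$ is a unit then $\Theta_n(\chi,s)$ is a unit for all $n\geq m$ and $s\geq1$.
\end{proposition}

\begin{proof} Let $\Omega_n$ be the $\T(\hat F_n)$-orbit of $(\varepsilon^\sharp,x)$. We check that $y\mapsto y^\sharp$ identifies $\Omega_m$ with $\Omega_n^G$. At $\p\mid p$, the orbit consists of the two orientations of $\varepsilon_\p^\sharp$. Away from $p$, it suffices to know that the stabilizer of $x$ has trivial $H^1(G,-)$. By Shapiro's lemma this is a local question. It is clear for pro-$\ell$ groups, and for the units of an unramified torus it follows from Lang's theorem.

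By \eqref{no-units}, $\T(F_n)$ acts freely on $\Omega_n$. Since $H^1(G,\T(F_n))=0$, we get $C_n(0)^G=C_m(0)$. The summand of $\theta_n(\chi)$ is $G$-invariant, and the norm of $t\in\T(\hat F)$ is $t^e$. Theorem \ref{base-change} therefore gives
\[ \theta_n(\chi)\equiv c_n\sum_{t\in C_m(0)}\chi(t)^e\,g_m\bigl(t(\varepsilon,x)\bigr)\equiv c_n\,\theta_m(\chi)^e. \]

Put $\alpha:=\prod_\p\alpha_\p$. By \eqref{no-units} and the relations $U_\p g_n=\alpha_\p g_n$,
\[ \sum_{t\in C_n(s)}\chi(t)\,g_n\bigl(t(y_{s-1}\rightarrow y_s,x)\bigr)=\alpha^s\,\theta_n(\chi). \]
Expand the left-hand side in terms of $f_n$. A term involving some $y_{\p,s-1}$ is invariant under a subgroup of order $p$ of $C_n(s)$, so its sum is divisible by $p$. What remains is $\alpha\,\Theta_n(\chi,s)$, which is therefore a unit. \end{proof}

\subsection{Nontriviality at the bottom layer}

For $v\in S'$ let $D_v$ be the Sylow $p$-subgroup of $V_v^0$. It is finite, and it is non-trivial because $\mu_p\subset K$.

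\begin{lemma} \label{local-norm}
Let $v\in S'$ and let $\phi$ be as in part (2) of Lemma \ref{eisenstein}, with $n=m$. There is $h\in\G(F_v)$ such that the function $\gamma\mapsto\sum_{\delta\in D_v}\phi(\gamma\delta h)$ is non-zero.
\end{lemma}

\begin{proof} Suppose not. Then $N:=\sum_{\delta\in D_v}\delta$ kills the smooth $\bar\F_p$-representation $\Pi$ of $\G(F_v)$ spanned by the right translates of $\phi$. Identify $B_v$ with $\mathrm M_2(F_v)$ so that $\cO_{K,v}\subset\mathrm M_2(\cO_{F,v})$. Let $\kappa$ be the residue field, let $\mathfrak t\subset\mathrm M_2(\kappa)$ be the reduction of $\cO_{K,v}$, and let $\Gamma(i)\subset\SL_2(\cO_{F,v})$ be the principal congruence subgroup of level $v^i$.

For $i\geq1$, the abelian group $\Gamma(i)/\Gamma(i+1)\simeq\mathfrak{sl}_2(\kappa)$ has order prime to $p$. So $\Pi^{\Gamma(i+1)}$ is a direct sum of eigenspaces, indexed by elements $Z\in\mathrm M_2(\kappa)/\kappa$. The set of $Z$ that occur is stable under conjugation by $\GL_2(\kappa)$. If some $Z\neq0$ occurs then some $Z\notin\mathfrak t/\kappa$ occurs, because the line $\mathfrak t/\kappa$ is not stable under conjugation.

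A non-trivial element of $D_v$ has order prime to $|\kappa|$ and centralizer $\mathfrak t$, so its fixed space in $\mathrm M_2(\kappa)/\kappa$ is $\mathfrak t/\kappa$. Thus the $D_v$-translates of an eigenvector for such a $Z$ lie in distinct eigenspaces, and $N$ does not kill it. It follows that $\Pi^{\Gamma(i+1)}=\Pi^{\Gamma(i)}$ for all $i\geq1$. Then $\Gamma(1)$ acts trivially on $\Pi$, and so does its normal closure $\SL_2(F_v)$. This contradicts Lemma \ref{eisenstein}. \end{proof}

For a compact open subgroup $U\subset\G(\hat F)$, consider the reduced norm
\[ \nr:Y(U):=\G(F)\backslash\G(\hat F)/U\longrightarrow Z(U):=F_+^\times\backslash\hat F^\times/\hat F^{\times2}\nr(U), \]
where $F_+^\times$ is the group of totally positive elements. We need the following case of \cite[Theorem 2.9 and Corollary 2.10]{CV}.

\begin{theorem}[Cornut--Vatsal] \label{CV-thm}
Let $\fr\notin\Sigma$ be inert in $K$, and let $\tau_1,\dots,\tau_d\in\T(\hat F)$ be pairwise distinct modulo $\T(F)\T(\hat F^\fr)$. For every $\gamma\in\G(F_\fr)$ outside a compact set,
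\[ \bigl\{(\tau_1t\gamma,\dots,\tau_dt\gamma):t\in\T(\hat F)\bigr\}\subset Y(U)^d \]
is a union of fibres of $Y(U)^d\rightarrow Z(U)^d$.
\end{theorem}

\begin{proposition} \label{chi}
There are an adapted point $x$ and a character $\chi$ of $C_m(0)$, of order prime to $p$, such that $\theta_m(\chi)$ is a unit.
\end{proposition}

\begin{proof} Choose $\fr\notin S$ inert in $K$. Start with a point $x'\in\X_m^p$ that is $0$ at $\Sigma$ and is fixed by $V_v^0$ for all $v\notin S$. Put $D:=\prod_{v\in S'}D_v$. By Lemma \ref{primitive}, and Lemma \ref{local-norm} applied at each $v\in S'$ in turn, we can change the components of $x'$ at $S'$ so that
\[ \phi(\gamma):=\sum_{\delta\in D}g_m\bigl(\gamma\delta(\varepsilon,x')\bigr)\bmod p \]
is a non-zero function on $\G(F)\backslash\G(\hat F)$. For $v\in S'$ the group $D_v$ then moves $x'_v$, since otherwise the sum would vanish. Choose $U$ so that $\phi$ factors through $Y(U)$. By Lemma \ref{eisenstein}, $\phi$ is non-constant on the fibre above some $z\in Z(U)$.

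Let $V^\fr=\prod_{v\neq\fr}V_v$ be the stabilizer of $(\varepsilon,x')$ in $\T(\hat F^\fr)$, and set $C:=\T(F)\backslash\T(\hat F)/V^\fr$. This profinite group has an open pro-$\ell$ subgroup with $\ell\neq p$, so its Sylow $p$-subgroup $P$ is finite. The image of $\T(\hat F^\fr)$ in $C$ is isomorphic to $\bigoplus_{v\neq\fr}\T(F_v)/V_v$. For $v\notin S'$ the summand is $0$, $\Z$ or $\Z/2\Z$, and for $v\in S'$ its $p$-primary torsion subgroup is $D_v$. So this image meets $P$ exactly in $D$. Consequently, representatives $\tau_1,\dots,\tau_d\in\T(\hat F)$ of $P/D$ satisfy the hypothesis of Theorem \ref{CV-thm}.

By class field theory, $Z(U)$ is generated by $\nr\T(\hat F)$ and a uniformizer at $\fr$. Hence there are $\gamma\in\G(F_\fr)$ outside any given compact set and $t\in\T(\hat F)$ with $\nr(\tau_1t\gamma)=z$. By Theorem \ref{CV-thm}, varying $t$ allows us to move the first coordinate freely in the fibre above $z$ while the other coordinates stay the same. Put $x:=\gamma x'$, which is adapted if the compact set is large enough. We have shown that the function
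\[ t\longmapsto\sum_{i=1}^d\phi(\tau_it\gamma)=\sum_{\tau\in P}g_m\bigl(\tau t(\varepsilon,x)\bigr)\bmod p \]
is non-constant, and in particular non-zero.

The group $C_m(0)$ is the quotient of $C$ by a pro-$\ell$ subgroup, so $P$ is also its Sylow $p$-subgroup. A non-zero $\F_p$-valued function on $C_m(0)/P$, a group of order prime to $p$, has a non-zero Fourier coefficient. This coefficient is the reduction of $\theta_m(\chi)$ for a character $\chi$ of $C_m(0)/P$. \end{proof}

We fix such $x$ and $\chi$ for the rest of the paper, and enlarge $\cO$ so that it contains the values of $\chi$. The ring $\cO$ is still unramified over $\Z_p$.

\section{Heegner points and their reduction at $\q$} \label{sec5}

This section contains the proof of Theorem \ref{main}, in the following form.

\begin{theorem} \label{main-body}
Let $n\geq m$ and let $\psi$ be a character of $\Gal(L_n/K_n)$. The order of vanishing of $L(E/K_n,\chi\psi,s)$ at $s=1$ is $0$ if $\psi$ is unramified at $\q$, and $1$ otherwise. In the second case, the $\chi\psi$-eigenspace of $E(\bar\Q)\otimes\C$ is a line spanned by a Heegner point.
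\end{theorem}

\subsection{Shimura curves and CM points}

Put $q_n:=|\cO_{F_n}/\q|$. Let $\breve F$ be the completion of the maximal unramified extension of $F_{n,\q}$, and let $\varpi$ be a uniformizer. Embed $\bar\Q$ in an algebraic closure of $\breve F$, whose valuation $\val$ is normalized by $\val(\varpi)=1$. Over $\breve F$, the curve $E$ is a Tate curve $\mathbb G_m/q_E^\Z$. The valuation of the Tate parameter defines a homomorphism
\[ \nu:E(\bar\Q)\longrightarrow\Q/\Z. \]
If $H/K_n$ is Galois with ramification index $e'$ at $\q$ then $\nu(E(H))$ is killed by $e'$.

Let $B'$ be the quaternion algebra obtained from $B\otimes_FF_n$ by changing the invariants at $\q$ and at one real place. Let $U_0\subset\G(\hat F_n^\q)$ be the stabilizer of a point of the prime-to-$\q$ part of $\X_n$, and let $U\subset U_0$ be a sufficiently small normal open subgroup. Let $X$ be the Shimura curve over $F_n$ attached to $B'^\times/F_n^\times$, with Iwahori level at $\q$ and level $U$ elsewhere. One can choose an embedding $K_n\subset B'$, and a compatible identification of the two algebras at the finite places other than $\q$, so that the following statements hold (\cite[\S\S9--11]{Ca}, \cite[\S3]{CV}, \cite{Gr}).
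\begin{itemize}
\item[(a)] The curve $X$ has a regular semistable model at $\q$. Its geometric special fibre consists of two copies of the special fibre of the curve with maximal level at $\q$, meeting at the supersingular points. For $i=1,2$, the $i$-th degeneracy map is an isomorphism on the $i$-th copy and is purely inseparable of degree $q_n$ on the other. The crossing points are indexed by
\[ Y:=\G(F_n)\backslash\bigl(\Z/2\Z\times\G(\hat F_n^\q)/U\bigr), \]
compatibly with the Hecke action away from $\q$.
\item[(b)] The points of $X$ with CM by $K_n$ are the $\T(F_n)$-orbits of pairs $(\delta,\gamma)$, where $\delta$ is an oriented edge of the tree at $\q$ and $\gamma\in\G(\hat F_n^\q)/U$. The group $G_{K_n}$ acts on them through $\T(\hat F_n)$, by the reciprocity map.
\item[(c)] Suppose that $\delta$ starts at the vertex fixed by $\T(F_{n,\q})$. Then $(\delta,\gamma)$ reduces to the crossing point $(0,\gamma)$. Its images under the degeneracy maps are a canonical lifting, whose deformation parameter has valuation at least $1$, and a quasi-canonical lifting of level one, whose parameter has valuation $1/(q_n+1)$.
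\end{itemize}
Fix $\delta$ as in (c) and an integer $s\geq1$. Choose $\gamma$ so that $(0,\gamma)$ lifts $(y_s,x)\in\X_n$, and let $z$ be the CM point $(\delta,\gamma)$.

\begin{proposition} \label{valuation}
There are a morphism $\Phi:X\rightarrow E$ over $F_n$, invariant under $U_0/U$, and an integer $c$ prime to $p$, such that
\[ \nu\bigl(\Phi(tz)\bigr)=\frac{c\,f_n\bigl(t(y_s,x)\bigr)}{q_n+1}\quad\text{in }\Q/\Z\qquad\text{for all }t\in\T(\hat F_n). \]
\end{proposition}

\begin{proof} Let $J$ be the Jacobian of $X$. The Jacquet--Langlands correspondence and Faltings's isogeny theorem give a non-zero homomorphism $\varphi:J\rightarrow E$ over $F_n$ that is invariant under $U_0/U$ and satisfies $\varphi T_w=a_w\varphi$ for almost all $w$. We take $\varphi$ not divisible by $p$. Since $E[p]$ is irreducible, $\varphi$ is then surjective on $p$-adic Tate modules.

By Lemma \ref{eisenstein}, there is such a $w$ that splits completely in the field of constants of $X$ and for which $\lambda:=a_w-\N w-1$ is prime to $p$. For every point $z'$ of $X$, the divisor $(T_w-\N w-1)z'$ has degree zero on each geometric component. Define $\Phi(z')$ to be its image under $\varphi$. The homomorphism $J\rightarrow E$ induced by $\Phi$ is $\lambda\varphi$.

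At $y\in Y$, the completed local ring is $\cO_{\breve F}[\![u,u']\!]/(uu'-\varpi)$, where $u$ is an equation of the first copy. The points that reduce to $y$ form the annulus $0<\val(u)<1$. This annulus is simply connected, so on it $\Phi$ lifts to an analytic map to $\mathbb G_m$, defined over $\breve F$. Such a map has the form $\beta u^{\kappa(y)}(1+h)$ with $\beta\in\breve F^\times$, $\kappa(y)\in\Z$ and $|h|<1$. On the annulus we thus have
\begin{equation} \label{slope}
\nu\circ\Phi=\kappa(y)\val(u)\pmod\Z.
\end{equation}
Hecke correspondences away from $\q$ are \'etale on the model and preserve the two copies. So $\kappa$ factors through $Y_n$ and has the Hecke eigenvalues of $E$. Hence $\kappa=cf_n$ with $c\in\Z$.

We show that $p\nmid c$. The character group of the toric part of $J$ at $\q$ is the first homology group of the dual graph, a saturated subgroup of $\Z[Y]$. Under this identification, $\kappa$ is, up to sign, the pull-back by $\lambda\varphi$ of a generator of the character group of $E$ (see \cite{BR}). By semistability, if $\tau$ is in the inertia group at $\q$ then $(\tau-1)T_pJ$ lies in the Tate module of the toric part. If $p\mid c$, applying $\lambda\varphi$ gives $(\tau-1)T_pE\subset pT_pE$. Then $E[p]$ is unramified at $\q$, contrary to part (3) of Assumption \ref{ass}.

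Finally, $tz$ satisfies the hypothesis of (c). Let $t_1,t_2$ be the pull-backs of the deformation parameters by the degeneracy maps, at the reduction of $tz$. By (a), they generate the maximal ideal of the local ring, and $u$ is a unit multiple of $t_2$ modulo the square of this ideal. By (c), it follows that $\val(u(tz))=1/(q_n+1)$. Now use \eqref{slope}. \end{proof}

\subsection{Nontriviality of Heegner points}

Let $V'\subset V_n(s)$ be the subgroup that fixes $\delta$, and set $\mathcal C:=\T(F_n)\backslash\T(\hat F_n)/V'$. This is the Galois group of an abelian extension $H/K_n$, and $\Phi(z)\in E(H)$. The group $\T(F_{n,\q})$ permutes transitively the $q_n+1$ edges that start at its fixed vertex, and the stabilizers are pro-$\ell$ groups, where $\q\mid\ell$. So \eqref{no-units} yields an exact sequence
\[ 1\longrightarrow I\longrightarrow\mathcal C\longrightarrow C_n(s)\longrightarrow1, \]
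in which $I$ is the inertia group at $\q$ and has order $q_n+1$. The character $\chi$ is trivial on $I$.

\begin{proposition} \label{nontrivial}
If $\psi$ is a character of $\mathcal C$ of $p$-power order that is non-trivial on $I$ then
\[ \sum_{t\in\mathcal C}\chi\psi(t)\,\Phi(tz)\neq0\quad\text{in }E(H)\otimes\bar\Q_p. \]
\end{proposition}

\begin{proof} Let $p^i>1$ be the order of $\psi(I)$, and let $L\subset H$ be the field fixed by $\ker\chi\cap\ker\psi$. The ramification index of $L/K_n$ at $\q$ is $p^i$. Consider
\[ P:=\sum_{t\in\ker\psi}\chi(t)\,\Phi(tz)\in E(L)\otimes\cO, \]
and extend $\nu$ linearly to a map $E(H)\otimes\cO\rightarrow\cO[1/p]/\cO$. Let $\sigma$ belong to the Sylow $p$-subgroup $\mathcal C_p$ of $\mathcal C$, on which $\chi$ is trivial. The group $I\cap\ker\psi$ has order $(q_n+1)/p^i$, so Proposition \ref{valuation} gives
\[ \nu(\sigma P)=\frac c{p^i}\sum_{t\in\sigma\ker(\psi)I/I}\chi(t)\,f_n\bigl(t(y_s,x)\bigr). \]
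Let $\sigma$ run over representatives in $\mathcal C_p$ of $\mathcal C/\ker(\psi)I$. The sum of these values is $c\,p^{-i}\,\Theta_n(\chi,s)$, which has exact order $p^i$ by Propositions \ref{propagation} and \ref{chi}. Hence some $\nu(\sigma P)$ is not killed by $p^{i-1}$.

Suppose that the sum in the statement vanishes. The group $\mathcal C_p$ acts on the span of the $\sigma P$ through the cyclic group $\psi(\mathcal C)$. As $\cO$ is unramified, the faithful characters of this cyclic group are conjugate over $\cO[1/p]$. So the components of $P$ at all of them vanish. Therefore $(\sigma_0-1)P$ is torsion, where $\sigma_0$ generates the subgroup of order $p$ of $\Gal(L/K_n)$.

Since $\bar\rho(G_L)\supset\SL_2(\F_p)$, the module $E(L)\otimes\cO$ is torsion-free. So all the $\sigma P$ belong to $E(L^{\sigma_0})\otimes\cO$. But $\sigma_0$ lies in the inertia group at $\q$, so $L^{\sigma_0}/K_n$ has ramification index $p^{i-1}$ there. Then $p^{i-1}$ kills every $\nu(\sigma P)$, which is a contradiction. \end{proof}

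\subsection{Completion of the proof of Theorem \ref{main-body}}

We use three known results about a ring class character $\xi$ of $K_n$. Note that $E$ has no complex multiplication, and that replacing $\xi$ by $\xi^{-1}$ changes neither the $L$-function nor the dimension of the eigenspace.
\begin{itemize}
\item If the $\xi$-period over $\T$ of some vector in the representation generated by $f_n$ is non-zero then $L(E/K_n,\xi,1)\neq0$ (Waldspurger, \cite{Wa}).
\item If the $\xi$-component of the image in $E$ of a CM point on a Shimura curve is non-zero then $L(E/K_n,\xi,s)$ has a simple zero at $s=1$ (Yuan--Zhang--Zhang, \cite[Theorems 1.2 and 1.3]{YZZ}).
\item Under the same hypothesis, the $\xi$-eigenspace of $E(\bar\Q)\otimes\C$ has dimension one (Nekov\'a\v r, \cite[Theorem 3.2]{Ne}).
\end{itemize}

Let $\psi$ be a character of $\Gal(L_n/K_n)$. Since $A\subset F_0^\times$, the non-trivial element of $\Gal(K_n/F_n)$ acts by inversion on this group of odd order. So $\psi$ is trivial on the ideles of $F_n$; that is, it is a ring class character. It is unramified outside $S$ and, by part (2) of Assumption \ref{ass2}, above $\Sigma\smallsetminus\{\q\}$. Having $p$-power order, it is trivial on the components of $V'$ above $S'\cup\{\fr,\q\}$. It therefore factors through $\mathcal C$ when $s$ is large.

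If $\psi$ is unramified at $\q$ then it factors through $C_n(s)$, and $\Theta_n(\chi\psi,s)\equiv\Theta_n(\chi,s)$ is a unit. The first result applies. If $\psi$ is ramified at $\q$ then Proposition \ref{nontrivial} allows us to apply the other two. \qed

\section{Applications to Mordell--Weil groups}

We deduce the rank bounds and then give classes of curves that satisfy our assumptions.

\subsection{Growth of Mordell--Weil ranks}

Recall that $k$ is the extension of $K$ cut out by $\chi$. It is solvable over $F_0$, and its degree over $K$ is prime to $p$.

\begin{theorem} \label{rank-body}
\begin{enumerate}
\item For all $n\geq m$ one has $\rank E(kL_n)\geq(1-p^{-n})[L_n:K_n]$.
\item If $a\in A$ and $p\nmid\ord_{\q_0}(a)$ then, for all $n\geq1$,
\[ \rank E\bigl(k(\mu_{p^n},a^{1/p^n})\bigr)\geq p^n-1,\qquad\rank E\bigl(k(a^{1/p^n})\bigr)\geq n. \]
\end{enumerate}
\end{theorem}

\begin{proof} By part (1) of Assumption \ref{ass2}, the inertia group at $\q$ in $\Gal(L_n/K_n)$ has order $p^n$. So $(1-p^{-n})[L_n:K_n]$ characters $\psi$ are ramified at $\q$. By Theorem \ref{main-body}, the corresponding characters $\chi\psi$ all occur in $E(kL_n)\otimes\C$. This proves (1).

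For (2), choose compatible roots $a_n=a^{1/p^n}$ and put $k':=kK_{\max(m,n)}=k(\mu_{p^n})$. The group $N:=\Gal(k'(a_n)/k')$ is cyclic of order $p^n$ and is equal to its inertia subgroup above $\q$. By Theorem \ref{main-body}, all its non-trivial characters occur in $E(k'(a_n))\otimes\C$, which gives the first inequality.

Let $P$ be an eigenvector for a faithful character of $N$. The group $\Gal(k'(a_n)/k(a_n))$ permutes the faithful characters of $N$ freely, so the trace of $P$ to $k(a_n)$ is non-zero. This trace lies in a sum of eigenspaces for faithful characters, so it is not fixed by the subgroup of order $p$ of $N$. Hence it does not belong to $E(k(a_{n-1}))\otimes\C$, and the rank increases at each layer. \end{proof}

\subsection{Curves satisfying the assumptions} \label{examples}

Over $\Q$, every semistable curve is covered.

\begin{corollary} \label{Q-coro}
Let $E/\Q$ be semistable and let $a\in\Q^\times$ have non-zero valuation at some prime $q$ of bad reduction. For every $p$ in a set of primes of density $1/4$, there is a solvable number field $k$ such that $\rank E\bigl(k(a^{1/p^n})\bigr)\geq n$ for all $n$.
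\end{corollary}

\begin{proof} Take the primes $p\equiv3\pmod4$ modulo which $q$ is not a square. For these, $[F_1:\Q]$ is odd and $q$ has even order. The remaining conditions exclude a set of density zero. \end{proof}

\begin{remark}
The curve $y^2+y=x^3-7x+6$ has rank $3$ and prime discriminant $5077$. It has $a_{11}=-6$, its representation modulo $11$ is surjective (\cite[Theorem 4]{Ma}), and $5077$ is not a square modulo $11$. So it has infinite rank over $k(5077^{1/11^\infty})$ for some solvable number field $k$.
\end{remark}

Since a finite extension of the ground field is allowed, semistability and modularity can be dropped.

\begin{corollary} \label{general-coro}
Let $E$ be an elliptic curve over a totally real field $F'$ and let $a\in F'^\times$. Suppose that, among the primes in the denominator of $j_E$, there is one at which $a$ is a unit and one at which it is not. For every $p$ in a set of primes of positive density, there is a finite extension $k/F'$ for which the inequalities in part (2) of Theorem \ref{rank-body} hold.

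In particular, every elliptic curve over a totally real field with non-integral $j$-invariant has infinite rank over a field of the form $k(a^{1/p^\infty})$, with $k$ a number field and $a\in k^\times$.
\end{corollary}

\begin{proof} By potential modularity (\cite{Wt}) and solvable base change, $E$ becomes modular and semistable over a totally real field $F_0\supset F'$. The two given primes lie below bad primes $\q_0'$ and $\q_0$ of $F_0$. Let $M_t$ be the field generated by $\mu_{2^t}$ and the Galois closure of $F_0$ over $\Q$. For $t$ large, neither $\N\q_0$ nor $\N\q_0'$ is a $2^t$-th power in $M_t$.

A group is not the union of two proper subgroups. So, by the Chebotarev density theorem, a set of primes $p$ of positive density split completely in $M_t$ and are such that neither norm is a $2^t$-th power modulo $p$. Both norms then have even order modulo $p$. Apart from a set of density zero, these primes satisfy Assumptions \ref{ass} and \ref{ass2} with $A=\langle a\rangle$, and Theorem \ref{rank-body} applies.

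For the last statement, first pass to a totally real quadratic extension in which a prime in the denominator of $j_E$ splits. Then choose $a$ with valuations $1$ and $0$ at the two factors. \end{proof}

\end{document}
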